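# A Norm That Is Easy to Approximate, but Not by a Semidefinite Program

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a norm in $\mathbb R^d$ which can be approximated within an absolute constant factor in polynomial time, although no projection of a spectrahedron of size $N$ approximates its unit ball better than within a factor of $\gamma(\ln d)^{-5}\sqrt{d/\ln N}$. Up to the logarithmic factor, this is the accuracy available for every norm. An explicit, exactly computable norm and a 0/1 polytope with a gap of $d^{1/4-\epsilon}$ are also discussed.

*Key words:* norm, approximation, John's ellipsoid, spectrahedron, list decoding, computational complexity.

## 1. Introduction and the Main Result

Suppose that a norm $\|\cdot\|$ in $\mathbb R^d$ is given once and for all, and that we want to estimate $\|x\|$ quickly. Barvinok [2] raised this question and improved on the factor $\sqrt d$ of John's ellipsoid by using polynomials of higher degree. Barvinok and Veomett [4] developed the question into a program: replace the unit ball $B$ by a set with a simple description, such as a polytope, a projection of a polytope or a section of the cone of positive semidefinite matrices.

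These convex models fall under one definition. A *shadow of size $N$* is an affine image of the intersection of the cone of $N\times N$ real positive semidefinite matrices with an affine subspace. Thus shadows are the sets described by semidefinite programs, and they include the projections of polytopes with $N$ facets. We say that $S$ *approximates $B$ within a factor of $\alpha$* if $B\subset S\subset\alpha B$.

By Theorem 1.1 of [3], for $1\le n\le d$ every unit ball is approximated by a shadow (in fact, a polytope) of size $N=8\binom{d+n}{n}$ within a factor of

$$O\Bigl(\sqrt{d/n}\Bigr)=O\left(\sqrt{\frac{d\ln d}{\ln N}}\right).$$

For projections of polytopes, this is sharp up to a logarithmic factor, as Litvak, Rudelson and Tomczak-Jaegermann [14] showed by means of a random body. However, one does not expect such a body to be tractable by any method.

Hence we ask whether the geometric approach succeeds for those norms which *can* be approximated quickly. Our main result is that it may fail as badly as possible.

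**(1.1) Theorem.** *There is an absolute constant $\gamma>0$ such that for every $d\ge2$ there is a norm $\|\cdot\|$ in $\mathbb R^d$, described by $d^{O(1)}$ bits, with the following properties.*

1. *Given that description and a point $x\in\mathbb Q^d$, a deterministic polynomial time algorithm computes a number $\rho(x)$ such that*
$$\|x\|\le\rho(x)\le200\|x\|.$$

2. *If a shadow of size $N\ge2$ approximates the unit ball of $\|\cdot\|$ within a factor of $\alpha$, then*
$$\alpha\ \ge\ \frac{\gamma}{\ln^5d}\sqrt{\frac d{\ln N}}.$$

We prove Theorem 1.1 in Section 4.

For this norm, semidefinite programs of polynomial size improve on John's bound by at most a power of $\ln d$. To match the accuracy of the polynomial time algorithm, they need size $\exp\{\Omega(d/\ln^{10}d)\}$. The description of the norm is chosen at random. As in [2] and [4], producing it is regarded as preprocessing.

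In Section 5, we give an explicit norm which is computable exactly in polynomial time and for which the gap is $d^{1/4-\epsilon}$. The same gap holds for a 0/1 polytope on which linear functions can be optimized in polynomial time. We do not know whether the exponent $1/2$ is possible for an exactly computable norm.

The best known example of a tractable body without a small linear or semidefinite description is the matching polytope, see Rothvoss [18] and the recent preprint [17]. That obstruction concerns fine approximation only: for any fixed $\epsilon>0$, a linear program of polynomial size approximates the matching polytope within a factor of $1+\epsilon$. Lower bounds for semidefinite approximations of constraint satisfaction problems were proved by Lee, Raghavendra and Steurer [13] and made exponential by Kothari and Lin [12]. Exponential bounds based on bounded independence are the subject of the recent preprint [1].

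The lemmas of Section 3 belong to this line of work. In particular, the idea of factoring a smoothed matrix-valued function with control over its Fourier expansion appears in [12]. We prove the versions that we need and claim no priority for them. Our contribution is a fast algorithm for a norm at which the lower bound reaches John's exponent $1/2$.

The algorithm uses list decoding of Reed–Solomon codes, which Buhai, Hsieh, Jain and Kothari [8] used to outperform low-degree tests. Hashing into buckets and then linking the buckets by a code is a device from sparse recovery, see [15].

## 2. Preliminaries

**(2.1) Polynomials on words.** Let $\Sigma$ be a set of $b\ge2$ letters and let $n\ge2$. We write $\mathbf E$ for the average over $\Sigma$ or $\Sigma^n$. For words $u,w\in\Sigma^n$, let $\operatorname{agr}(u,w)$ be the number of indices $i$ with $u_i=w_i$.

Let $\chi_0=1,\chi_1,\ldots,\chi_{b-1}$ be an orthonormal basis of real functions on $\Sigma$. For $a=(a_1,\ldots,a_n)$, let $\chi_a(u)=\prod_i\chi_{a_i}(u_i)$ and let $|a|$ be the number of non-zero entries of $a$. A *polynomial of degree at most $k$* is a combination of the functions $\chi_a$ with $|a|\le k$. Equivalently, it is a sum of functions each depending on at most $k$ letters. We allow matrix coefficients.

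Let $g^{\le k}$ denote the orthogonal projection of $g$ onto the space of such polynomials. For every $u$, the sum $\sum_{|a|\le k}\chi_a^2(u)$ equals the number of its terms, which is at most $(nb)^k$. Hence for scalar $g$ we have

$$\bigl|g^{\le k}(u)\bigr|\le(nb)^{k/2}\bigl(\mathbf E g^2\bigr)^{1/2}.\tag{2.1.1}$$

By a theorem of Bourgain [6], see also Theorem 10.39 of [16], there is an absolute constant $C\ge1$, independent of $n$ and $b$, such that

$$\bigl(\mathbf E|g^{\le k}|^6\bigr)^{1/6}\le C^k\bigl(\mathbf E|g|^6\bigr)^{1/6}.\tag{2.1.2}$$

The same inequality holds if $g$ takes values in a Euclidean space. To see that, apply (2.1.2) to $\langle g,\xi\rangle$ and average the sixth powers over a standard Gaussian vector $\xi$.

**(2.2) Trace inequalities.** For a matrix $X$, let $\|X\|_p=(\operatorname{tr}|X|^p)^{1/p}$. If $X$ and $Y$ are positive semidefinite and $1<p\le2$, then

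$$\operatorname{tr}\bigl|X^{1/2}-Y^{1/2}\bigr|^{2p}\le\operatorname{tr}\bigl(X^{p/2}-Y^{p/2}\bigr)^2\le\frac{\operatorname{tr}\bigl(X^p-Y^p-pY^{p-1}(X-Y)\bigr)}{p-1}.\tag{2.2.1}$$

The first inequality is a case of the Birman–Koplienko–Solomyak–Ando inequality

$$\|U^t-V^t\|_r\le\bigl\||U-V|^t\bigr\|_r,$$

valid for positive semidefinite $U,V$, for $0<t\le1$ and $r\ge1$; see Theorem X.1.3 of [5]. We take $t=1/p$ and $r=2p$.

For scalars, the second inequality reduces to $(2-p)x^p+2(p-1)x^{p/2}\ge px$, which is the weighted arithmetic-geometric mean inequality. For matrices, we apply the scalar case to every pair of eigenvalues of $X$ and $Y$ and sum, weighting each pair by the squared scalar product of the corresponding unit eigenvectors.

**(2.3) Shadows and factorizations.** We use the following standard fact, see [9]. Let $S$ be a shadow of size $N$, let $x_i\in S$ be points and let $g_j$ be affine functions which are non-negative on $S$. Then

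$$g_j(x_i)=\operatorname{tr}(A_iD_j)$$

for some positive semidefinite matrices $A_i,D_j$ of size $N+1$.

Indeed, let $S$ be the image under $\pi$ of the set of positive semidefinite matrices in an affine subspace $\mathcal A$. Passing to the range of such a matrix of the largest rank, we may assume that $\mathcal A$ contains a positive definite matrix. By semidefinite duality, $g_j(\pi(X))=\operatorname{tr}(XY_j)+\beta_j$ on $\mathcal A$, where $Y_j$ is positive semidefinite and $\beta_j\ge0$. Writing $x_i=\pi(X_i)$, we let $A_i=X_i\oplus1$ and $D_j=Y_j\oplus\beta_j$.

**(2.4) List decoding.** Let $\mathbb F$ be the field with $q$ elements and let $\mu(i,y)$, $(i,y)\in\mathbb F^2$, be non-negative integers. The weighted algorithm of Guruswami and Sudan [10] lists all polynomials $f$ over $\mathbb F$ of degree at most $K$ such that

$$\sum_{i\in\mathbb F}\mu\bigl(i,f(i)\bigr)>\Bigl(K\sum_{i,y}\mu^2(i,y)\Bigr)^{1/2}.$$

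It runs in deterministic time polynomial in $q$ and $\max\mu$.

## 3. Two Lemmas

With $n$, $b$ and $C$ as in Section 2.1, let

$$\kappa=2^8eC^6,\qquad\eta=\frac1{\ln(nb)}\qquad\text{and}\qquad\theta=\frac\eta{15\kappa}.$$

For a function $g$ on $\Sigma^n$, let $(Tg)(u)$ be the expectation of $g(w)$, where $w$ is obtained from $u$ as follows: independently, each letter is kept with probability $\theta$ and otherwise is replaced by a uniform random letter. Thus $T\chi_a=\theta^{|a|}\chi_a$.

The first lemma says that $T$ turns a positive semidefinite function into the square of a polynomial, up to an exponentially small error.

**(3.1) Lemma.** *Let $A(w)$, $w\in\Sigma^n$, be $N\times N$ positive semidefinite matrices of trace at most $1$. Then for every $k\ge1$ there is a polynomial $Q$ of degree at most $k$, with rectangular matrix coefficients, such that*

$$\bigl(\mathbf E\|TA-Q^\top Q\|_2^2\bigr)^{1/2}\le5N4^{-k}.$$

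**Proof.** Let $p=1+\eta$, so $1<p<2$. For $\sigma\in\Sigma$, we define the column vector

$$\phi(\sigma)=\bigl(1,\ \kappa^{-1/2}\chi_1(\sigma),\ \ldots,\ \kappa^{-1/2}\chi_{b-1}(\sigma)\bigr)^\top.$$

First, we consider a single letter. Let $X(\sigma)$ be positive semidefinite matrices of an arbitrary common size and let $\bar X=\mathbf EX$. We claim that there is a positive semidefinite matrix $Y$ such that, for all $\sigma$,

$$(\phi(\sigma)\otimes I)^\top Y(\phi(\sigma)\otimes I)=(1-\theta)\bar X+\theta X(\sigma)\quad\text{and}\quad\operatorname{tr}Y^p\le\Bigl(1+\frac1n\Bigr)\mathbf E\operatorname{tr}X^p.\tag{3.1.1}$$

We may assume that $\mathbf E\operatorname{tr}X^p=1$. Let $H_a=\mathbf E(\chi_aX^{1/2})$, let $H$ be the block row $(H_0,\sqrt\kappa H_1,\ldots,\sqrt\kappa H_{b-1})$, and let

$$Y=(1-\theta)(\bar X\oplus0\oplus\cdots\oplus0)+\theta H^\top H.$$

Since $H(\phi(\sigma)\otimes I)=X^{1/2}(\sigma)$, the identity in (3.1.1) holds.

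Let $\Delta=X^{1/2}-\bar X^{1/2}$ and $\delta=1-\operatorname{tr}\bar X^p$. By Parseval's identity,

$$HH^\top=H_0^2+\kappa\sum_{a\ge1}H_a^2\ \preceq\ \bar X+\kappa\,\mathbf E\Delta^2.$$

Averaging (2.2.1), we get $\mathbf E\operatorname{tr}|\Delta|^{2p}\le\delta/\eta$. The matrices $H^\top H$ and $HH^\top$ have the same non-zero eigenvalues, so

$$\|Y\|_p\le\|\bar X\|_p+\theta\kappa\,\mathbf E\|\Delta^2\|_p\le(1-\delta)^{1/p}+\theta\kappa(\delta/\eta)^{1/p}.$$

Treating the cases $t\ge n^{-2}$ and $t<n^{-2}$ separately, we see that $t^{1/p}\le e^2t+1/n$ for all $t\ge0$. Therefore

$$\|Y\|_p\le1-\frac\delta2+\frac{e^2\delta}{15}+\frac1{15n}\le1+\frac1{15n},$$

which proves (3.1.1).

Now we apply (3.1.1) to $A$ as a function of the first letter, for every choice of the other letters. We obtain a positive semidefinite function of $n-1$ letters, and we repeat the procedure. After $n$ steps, we get a single positive semidefinite matrix $Y$ such that

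$$(TA)(u)=\Phi(u)^\top Y\Phi(u)\quad\text{and}\quad\operatorname{tr}Y^p\le e,$$

where $\Phi(u)=\phi(u_n)\otimes\cdots\otimes\phi(u_1)\otimes I$.

Let $G(u)=Y^{1/2}\Phi(u)$. Then $G^\top G=TA$, and hence $\|G(u)\|_2\le1$ for all $u$. Moreover,

$$G=\sum_a\kappa^{-|a|/2}\chi_aZ_a,$$

where $Z_a$ are the block columns of $Y^{1/2}$. The sum of $\|Z_a\|_2^2$ over $|a|=j$ is a sum of at most $N(nb)^j$ diagonal entries of $Y$. By Hölder's inequality, it does not exceed

$$\|Y\|_p\bigl(N(nb)^j\bigr)^{\eta/p}\le Ne^{j+1}.$$

Let $Q=G^{\le k}$ and $R=G-Q$. Using (2.1.2) for the second estimate, we get

$$\mathbf E\|R\|_2^2\le eN\sum_{j>k}(e/\kappa)^j\le N2^{-8k}C^{-6k}\quad\text{and}\quad\mathbf E\|R\|_2^6\le64C^{6k}.$$

By the Cauchy–Schwarz inequality, $\mathbf E\|R\|_2^4\le8\sqrt N\,2^{-4k}$. Since

$$\|TA-Q^\top Q\|_2\le2\|R\|_2+\|R\|_2^2,$$

the lemma follows. $\square$

Let us call a finite non-empty family $\mathcal C$ of words, possibly with repetitions, *$k$-uniform* if

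$$\frac1{|\mathcal C|}\sum_{c\in\mathcal C}g^2(c)\le2\,\mathbf Eg^2$$

for every polynomial $g$ of degree at most $2k$.

**(3.2) Lemma.** *Let $k\ge1$, let $\mathcal C$ be a $k$-uniform family, and let $\mathcal W\subset\Sigma^n$ contain all words except for a fraction of at most $(nb)^{-2k-2}$. Suppose that $0<\tau\le\theta n/2$ and that*

$$\tau-\operatorname{agr}(w,c)=\operatorname{tr}\bigl(A(w)D(c)\bigr)\quad\text{for all}\quad w\in\mathcal W,\ c\in\mathcal C,$$

*where $A(w)$ and $D(c)$ are $N\times N$ positive semidefinite matrices. Then $N\ge2^k/3$.*

**Proof.** We begin by rescaling the matrices, cf. [7]. Let us restrict them to the orthogonal complement of the common kernel of the matrices $A(w)$, and let $M$ be a convex combination of the $A(w)$ with the largest determinant. We replace $A$ by $M^{-1/2}AM^{-1/2}$ and $D$ by $M^{1/2}DM^{1/2}$. The maximality of the determinant gives $\operatorname{tr}A(w)\le N$. Since $I$ is now a convex combination of the $A(w)$, we also have $\operatorname{tr}D(c)\le\tau$. Scaling once more and padding by zeros, we may assume that

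$$\operatorname{tr}A(w)\le1\quad\text{and}\quad\operatorname{tr}D(c)\le N\tau.$$

Let $A(w)=0$ for $w\notin\mathcal W$. Then for all $w\in\Sigma^n$ we have

$$\operatorname{tr}\bigl(A(w)D(c)\bigr)=\tau-\operatorname{agr}(w,c)+r_c(w),\tag{3.2.1}$$

where $r_c$ vanishes on $\mathcal W$ and $|r_c|\le n$. By (2.1.1),

$$\bigl|(Tr_c)^{\le2k}(c)\bigr|\le(nb)^k\cdot n(nb)^{-k-1}=\frac1b.$$

We apply $T$ to (3.2.1) in the variable $w$, project onto the polynomials of degree at most $2k$, and evaluate at $c$. For $F=(TA)^{\le2k}$ and every $c\in\mathcal C$, this gives

$$\operatorname{tr}\bigl(F(c)D(c)\bigr)\le\tau-\theta n-\frac{(1-\theta)n}b+\frac1b\le-\tau.\tag{3.2.2}$$

Let $Q$ be the polynomial of Lemma 3.1. Since $Q^\top Q$ has degree at most $2k$,

$$F-Q^\top Q=(TA-Q^\top Q)^{\le2k}.$$

Applying $k$-uniformity to each entry of this polynomial, we find a word $c\in\mathcal C$ such that

$$\|F(c)-Q(c)^\top Q(c)\|_2\le5\sqrt2\,N4^{-k}\le9N4^{-k}.$$

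As $Q(c)^\top Q(c)$ and $D(c)$ are positive semidefinite, $\operatorname{tr}(F(c)D(c))\ge-9N^24^{-k}\tau$. Comparing this with (3.2.2), we obtain $9N^2\ge4^k$. $\square$

## 4. Proof of Theorem 1.1

We first construct a norm suited to one range of sizes $N$. Let $K\ge64$, $b\ge2$ and $q=2^\ell$ be powers of $2$ such that

$$q\ge bK\ell.$$

In particular, $\ell\ge7$. Let $k=\lfloor K/10\rfloor$, let $\mathbb F$ be the field with $q$ elements, and let $\mathcal P$ be the set of the $q^K$ polynomials over $\mathbb F$ of degree less than $K$. Our words have length $n=q$, and their letters are indexed by $\mathbb F$.

**(4.1) Buckets and tags.** To every pair $(f,i)\in\mathcal P\times\mathbb F$ we assign a *bucket* $h_f(i)\in\Sigma$ and a *tag* $v_f(i)\in\mathbb F^2$. Thus $h_f$ is a word. We require the following properties, where $J\subset\mathcal P$ is an arbitrary set of $b$ polynomials.

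(a) For every word $w$, at most $2q\ell$ pairs $(f,i)\in J\times\mathbb F$ satisfy $h_f(i)=w_i$.

(b) For every choice of $u_i\in\mathbb F^2$, $i\in\mathbb F$, at most $4q$ pairs $(f,i)\in J\times\mathbb F$ satisfy $v_f(i)=u_i$.

(c) If $f\ne f'$, then $\operatorname{agr}(h_f,h_{f'})\le6q/b$.

(d) The family $\{h_f:\ f\in\mathcal P\}$ is $k$-uniform.

To obtain such an assignment, we identify $\mathcal P\times\mathbb F$ with the field of $q^{K+1}$ elements and pick a uniform random polynomial of degree less than $2q\ell$ over that field. We read $h_f(i)$ and $v_f(i)$ from the first $\log_2b+2\ell$ bits of its value at $(f,i)$. The assignment is described by $q^{O(1)}$ bits and is computable in time $q^{O(1)}$. Its values at any $2q\ell$ distinct pairs are independent and uniform.

By the union bound, and since $Kb\le q$, the probabilities that (a), (b) and (c) fail are at most, respectively,

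$$q^{Kb}b^q\binom{bq}{2q\ell}b^{-2q\ell}\le q^{2q}\Bigl(\frac e{2\ell}\Bigr)^{2q\ell}\le q^{-2q},$$

$$q^{Kb}q^{2q}\binom{bq}{4q}q^{-8q}\le q^{3q}\Bigl(\frac{eb}{4q^2}\Bigr)^{4q}\le q^{-q},$$

and $q^{2K}q^{-6K}$. In the last case we used

$$\binom q{6q/b}b^{-6q/b}\le(e/6)^{6q/b}\le2^{-6K\ell}=q^{-6K}.\tag{4.1.1}$$

For (d), we choose the basis $\chi_a$ with values $\pm1$, which is possible because $b$ is a power of $2$. Let $\Gamma$ be the matrix with the entries

$$q^{-K}\sum_{f\in\mathcal P}\chi_a(h_f)\chi_{a'}(h_f)\quad\text{for}\quad|a|,|a'|\le2k.$$

Its size is at most $q^{4k}$. The words $h_f$ are uniform and pairwise independent, so the expectation of $\|\Gamma-I\|_2^2$ is at most $q^{8k-K}\le q^{-K/5}$. Property (d) holds whenever $\|\Gamma-I\|_2\le1$.

Hence (a)–(d) hold simultaneously with probability close to $1$, and we fix such an assignment.

**(4.2) The norm.** Let $m=12\ell^3$. We choose vectors $s_y\in\{-1,1\}^m$, $y\in\mathbb F^3$, such that

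$$|\langle s_y,s_{y'}\rangle|\le m/\ell\quad\text{for}\quad y\ne y'.$$

Random vectors will do, since by Hoeffding's inequality the probability of failure is at most $q^6e^{-6\ell}<1$. Replacing $s_y$ by $-s_y$ where necessary, we make the first coordinate of every $s_y$ equal to $1$.

For $z\in\mathbb R^m$, let

$$|z|=\max\Bigl\{\frac1\ell\|z\|_\infty,\ \ \frac1m\max_y|\langle s_y,z\rangle|\Bigr\}.$$

Thus $|s_y|=1$. Let $V$ be the space of arrays $x=(x_{ij})$, where $i\in\mathbb F$, $j\in\Sigma$ and $x_{ij}\in\mathbb R^m$, so $\dim V=12qb\ell^3$. We introduce an auxiliary norm

$$[x]=\frac1q\sum_{i\in\mathbb F}\max_{j\in\Sigma}|x_{ij}|.$$

For $f\in\mathcal P$, let $y_f(i)=\bigl(f(i),v_f(i)\bigr)\in\mathbb F^3$. Let $a_f\in V$ be the array which, for each $i$, has the vector $s_{y_f(i)}$ in the cell $(i,h_f(i))$, and which is zero in all other cells. The norm that we need is

$$\|x\|=\min_{\lambda\in\mathbb R^{\mathcal P}}\Bigl(\|\lambda\|_1+b\Bigl[x-\sum_f\lambda_fa_f\Bigr]\Bigr).\tag{4.2.1}$$

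We claim that

$$\Bigl[\sum_f\lambda_fa_f\Bigr]\le6\max\Bigl\{\|\lambda\|_\infty,\ \frac{\|\lambda\|_1}b\Bigr\}.\tag{4.2.2}$$

By convexity, it suffices to show that $[x]\le6$ for $x=\sum_{f\in J}\pm a_f$ with $|J|=b$. For each $i$, let $w_i$ be a letter $j$ maximizing $|x_{ij}|$. If the maximum defining $|x_{iw_i}|$ is attained at some $s_y$, let $u_i$ consist of the last two coordinates of $y$. Otherwise, choose $u_i$ arbitrarily.

The contribution of $f\in J$ to this maximum is $0$ if $h_f(i)\ne w_i$, is at most $1/\ell$ if $v_f(i)\ne u_i$, and is always at most $1$. By (a) and (b), we get $q[x]\le2q+4q$, which proves (4.2.2).

**(4.3) The algorithm.** Given $x\in V$, we proceed in three steps.

*Step 1.* For every cell $(i,j)$, find a $y\in\mathbb F^3$ maximizing $|\langle s_y,x_{ij}\rangle|$. Mark the point $(i,y_1)\in\mathbb F^2$, where $y_1$ is the first coordinate of $y$.

*Step 2.* Find the list $\mathcal L$ of all $f\in\mathcal P$ whose graph contains more than $q/2$ marked points.

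*Step 3.* Output the minimum $\rho(x)$ of the expression in (4.2.1) over the vectors $\lambda$ supported on $\mathcal L$.

At most $qb$ points are marked and $q/2\ge\sqrt{Kqb}$, so Step 2 takes polynomial time by Section 2.4. In particular, $|\mathcal L|=q^{O(1)}$, and Step 3 is a linear program of polynomial size. Clearly, $\rho(x)\ge\|x\|$.

To bound $\rho(x)$ from above, let $\nu=\|x\|>0$ and write

$$x=\sum_f\lambda_fa_f+z,\quad\text{where}\quad\|\lambda\|_1+b[z]=\nu.$$

We claim that $\mathcal L$ contains every $f$ with $|\lambda_f|>30\nu/b$. Let us fix such an $f$ and let

$$\epsilon_i=\bigl|x_{i,h_f(i)}-\lambda_fs_{y_f(i)}\bigr|.$$

By (c),

$$\frac1q\sum_i\epsilon_i\le\frac6b\|\lambda\|_1+[z]\le\frac{6\nu}b.$$

Hence $\epsilon_i\le12\nu/b<\frac25|\lambda_f|$ for more than $q/2$ indices $i$. For each such $i$, the quantity $|\langle s_y,x_{i,h_f(i)}\rangle|/m$ exceeds $\frac35|\lambda_f|$ if $y=y_f(i)$, and is less than

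$$\Bigl(\frac1\ell+\frac25\Bigr)|\lambda_f|<\frac35|\lambda_f|$$

for every other $y$. Therefore the point $(i,f(i))$ is marked, and the claim follows.

Let us now move the terms $\lambda_fa_f$ with $f\notin\mathcal L$ into $z$. By (4.2.2), this increases $[z]$ by at most $180\nu/b$. We conclude that

$$\|x\|\le\rho(x)\le181\|x\|.$$

**(4.4) The lower bound.** For a word $w$, let $\psi_w(x)$ be the sum over $i$ of the first coordinates of the vectors $x_{iw_i}$. Then

$$\psi_w(a_f)=\operatorname{agr}(w,h_f)\quad\text{and}\quad|\psi_w(z)|\le q\ell\,[z]\quad\text{for all}\quad z\in V.$$

Let $\mathcal W$ be the set of words $w$ such that $\operatorname{agr}(w,h_f)\le6q/b$ for all $f\in\mathcal P$. By (4.1.1), the fraction of words outside $\mathcal W$ is at most $q^{-5K}\le(qb)^{-2k-2}$. From (4.2.1),

$$\psi_w(x)\le\frac{q\ell}b\|x\|\quad\text{for all}\quad w\in\mathcal W,\ x\in V.$$

Suppose that a shadow $S$ of size $N$ approximates the unit ball within a factor of $\alpha$, and let $\tau=\alpha q\ell/b$. The points $a_f$ lie in $S$, and the functions $\tau-\psi_w$, $w\in\mathcal W$, are non-negative on $S$. By Section 2.3, the numbers $\tau-\operatorname{agr}(w,h_f)$ admit a factorization as in Lemma 3.2, with matrices of size $N+1$.

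If $N+1<2^k/3$, then (d) and Lemma 3.2 imply that $\tau>\theta q/2$. Thus, for an absolute constant $0<\gamma_1\le1$,

$$\alpha>\frac{\theta b}{2\ell}\ge\frac{\gamma_1b}{\ell^2}\quad\text{provided}\quad N+1<2^k/3.\tag{4.4.1}$$

**(4.5) Choosing the parameters.** Let $L=\lceil\log_2d\rceil$. We call $K$ *admissible* if it is a power of $2$ with $K\ge64$ and $96KL^5\le d$. For an admissible $K$, let $b$ be the largest power of $2$ such that $24b^2KL^5\le d$, and let $q=2^\ell$ be the smallest power of $2$ such that $q\ge bKL$.

Then $b\ge2$ and $q<2bKL\le d$, so $\ell\le L$. The construction above therefore produces a normed space $V_K$ with

$$\dim V_K\le24b^2KL^4\le d/L.$$

There are at most $L$ admissible numbers $K$. We identify $\mathbb R^d$ with the direct sum of the spaces $V_K$ and of the necessary number of copies of $\mathbb R$, and we define the norm as the maximum of the norms of the components. Part (1) of the theorem follows by Section 4.3.

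Suppose that a shadow $S$ of size $N\ge2$ approximates the unit ball within a factor of $\alpha$. Let $K\ge64$ be the smallest power of $2$ such that $N+1<2^{\lfloor K/10\rfloor}/3$, so $K=O(\ln N)$. If $K$ is admissible, we apply (4.4.1) to the projection of $S$ onto $V_K$ and obtain

$$\alpha\ge\frac{\gamma_1}{L^2}\sqrt{\frac d{96KL^5}}.$$

If $K$ is not admissible, the same inequality holds because its right hand side is less than $1$. This proves Part (2). $\square$

## 5. An Extension to Exactly Computable Norms

If we settle for a smaller exponent, we can dispense both with the random choices and with the constant factor in the algorithm.

Let $\mathbb F$ be the field with $q$ elements, let $K$ be an integer with $4\le K\le q/9$, and let $t=\lceil2\sqrt{Kq}\rceil$. We call a set $U\subset\mathbb F^2$ *feasible* if it lies in the graph of a polynomial of degree less than $K$ or in the union of $t$ vertical lines $\{i\}\times\mathbb F$. In the space of real functions on $\mathbb F^2$, of dimension $d=q^2$, we define

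$$\|x\|=\max_{U\text{ feasible}}\ \sum_{(i,y)\in U}|x(i,y)|.$$

Let $B$ be the unit ball of this norm and let $P$ be the convex hull of the indicators of the feasible sets.

**(5.1) Theorem.** *The value of $\|x\|$ and the maximum of a linear function on $P$ can be computed exactly in deterministic polynomial time. On the other hand, there is an absolute constant $\gamma>0$ such that if a shadow of size $N$ approximates $B$ or $P$ within a factor of*

$$\alpha\le\frac\gamma{\ln q}\sqrt{\frac qK},$$

*then $N+1\ge2^{\lfloor K/4\rfloor}/3$.*

For example, let $K=\lceil d^\epsilon\rceil$ for a fixed $0<\epsilon<1/4$. Then the factor $d^{1/4-\epsilon}$ requires size $\exp\{\Omega(d^\epsilon)\}$.

**Proof.** Since subsets of feasible sets are feasible, both computational problems reduce to finding a feasible set of the largest weight for a given $x\ge0$. Let $\sigma_i=\sum_yx(i,y)$. Let $I$ index the $t$ largest of these sums and let $\sigma=\min_{i\in I}\sigma_i$. The heaviest union of $t$ vertical lines has weight $\sum_{i\in I}\sigma_i$. If $\sigma=0$, that union is optimal.

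Suppose that $\sigma>0$ and let

$$x'(i,y)=\frac{x(i,y)}{\max\{\sigma_i,\sigma\}}.$$

If the graph of $f$ is heavier than that union, then

$$\sum_{i\notin I}x\bigl(i,f(i)\bigr)>\sum_{i\in I}\Bigl(\sigma_i-x\bigl(i,f(i)\bigr)\Bigr)\ge\sigma\sum_{i\in I}\Bigl(1-x'\bigl(i,f(i)\bigr)\Bigr),$$

and hence $\sum_ix'(i,f(i))>t$. As in soft-decision decoding [11], we round the weights by letting $\mu=\lfloor qx'\rfloor$. Then

$$\sum_{i,y}\mu^2(i,y)\le q^3\quad\text{and}\quad\sum_i\mu\bigl(i,f(i)\bigr)>q(t-1)\ge\sqrt{Kq^3}.$$

By Section 2.4, we can compute in polynomial time a list containing all such $f$. It remains to compare the weights of their graphs.

For the lower bound, let $\Sigma=\mathbb F$, $n=b=q$ and $k=\lfloor K/4\rfloor$. The values of a random polynomial of degree less than $K$ at any $K$ points are independent and uniform. Hence these polynomials, regarded as words, form a $k$-uniform family $\mathcal C$.

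Let $\mathcal W$ be the set of words which agree with each $f\in\mathcal C$ in at most $t$ places. Since $t!\ge(t/e)^t\ge q^{t/2}\ge q^{3K}$, the fraction of the remaining words is at most

$$q^K/t!\le q^{-2K}\le(nb)^{-2k-2}.$$

Let $\mathbf 1_w$ denote the indicator of the graph of a word $w$. For $w\in\mathcal W$, that graph meets every feasible set in at most $t$ points.

If $B\subset S\subset\alpha B$, we apply Section 2.3 to the points $\mathbf 1_w/t$ and the functions $\alpha t-t\langle\mathbf 1_f,x\rangle$. If $P\subset S\subset\alpha P$, we apply it to the points $\mathbf 1_f$ and the functions $\alpha t-\langle\mathbf 1_w,x\rangle$. In either case we obtain a factorization of size $N+1$ of the numbers $\alpha t-\operatorname{agr}(w,f)$, where $w\in\mathcal W$ and $f\in\mathcal C$.

Since $t\le3\sqrt{Kq}$, for $\gamma=1/(180\kappa)$ we have $\alpha t\le\theta q/2$. Lemma 3.2 completes the proof. $\square$

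**(5.2) Remark.** The norm of Theorem 5.1 has a large group of symmetries. It is invariant under all changes of signs and under the maps $(i,y)\mapsto(i+a,\ y+f(i))$ with $a\in\mathbb F$ and $\deg f<K$, which permute the coordinates transitively. Nevertheless, it is also poorly approximated by polynomials in the sense of [2].

Indeed, let $p$ be a non-negative homogeneous polynomial of degree $2r\le K$ such that $p^{1/2r}(x)\le\|x\|\le\alpha p^{1/2r}(x)$ for all $x$. The average of $p(\mathbf 1_w)$ over $w\in\mathcal C$ is equal to its average over all words. Therefore

$$(q/\alpha)^{2r}\le t^{2r}+q^{2r-2K}\le2t^{2r},$$

and so $\alpha\ge\frac16\sqrt{q/K}$.
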